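\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{theoremletter}{Theorem}
\renewcommand{\thetheoremletter}{\Alph{theoremletter}}
\newcommand{\C}{\mathbb{C}}\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cN}{\mathcal{N}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cK}{\mathcal{K}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cL}{\mathcal{L}}\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cP}{\mathcal{P}}\newcommand{\cH}{\mathcal{H}}\newcommand{\sE}{\mathsf{E}}
\newcommand{\Tr}{\operatorname{Tr}}\newcommand{\tr}{\operatorname{tr}}
\newcommand{\TL}{\mathrm{TL}}\newcommand{\Hom}{\operatorname{Hom}}
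\newcommand{\diag}{\operatorname{diag}}\newcommand{\dist}{\operatorname{dist}}
\newcommand{\ot}{\otimes}\newcommand{\al}{\alpha}\newcommand{\be}{\beta}
\newcommand{\ga}{\gamma}\newcommand{\la}{\lambda}\newcommand{\ka}{\kappa}
\newcommand{\eps}{\varepsilon}\newcommand{\dd}{\mathrm{d}}
\newcommand{\ito}[1]{|\!|\!|#1|\!|\!|}

\begin{document}

\begin{center}
{\Large\bf Unclassifiably many hyperfinite subfactors with the\\[0.5ex] Temperley--Lieb standard invariant}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}\noindent
We prove that whenever the $A_\infty$ standard invariant of an index larger than $4$ arises from a finite dimensional commuting square, it arises from unclassifiably many hyperfinite subfactors. This applies in particular at $\|E_{10}\|^2\approx 4.0264$, the smallest index above $4$ at which an irreducible hyperfinite subfactor is known to exist. Our subfactors have no nontrivial central sequences and have trivial relative fundamental group. The construction uses no group action. It rests on a free Brownian motion that moves a biunitary connection over a definite distance, loses arbitrarily little biunitarity, and opens a spectral gap.
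\end{abstract}

\section{Introduction and statement of the main results}

By Popa's theorem \cite{Po94}, a strongly amenable standard invariant determines a hyperfinite subfactor up to isomorphism. The most basic invariant outside the scope of this theorem is the Temperley--Lieb, or $A_\infty$, standard invariant of index $\delta^2>4$. It is contained in every standard invariant of that index, and for $\delta^2<(5+\sqrt{13})/2$ it is the only irreducible one \cite{Ha94}. Brothier and Vaes \cite{BV13} single out two open problems about it: for which $\delta$ does it come from a hyperfinite subfactor, and is that subfactor then unique? This article is about the second problem.

Bisch, Nicoara and Popa \cite{BNP07} found continuum many irreducible hyperfinite subfactors of index $6$ with the same standard invariant, by amplifying a subfactor with trivial relative fundamental group. In \cite{BV13}, it is shown that the classification problem at index $6$ contains the conjugacy problem for ergodic transformations. Both articles use the group-type subfactors of \cite{BH96}, and obtain their examples from Bernoulli actions of a nonamenable group. For the $A_\infty$ invariant of small index, no such group is available. The examples come instead from explicit commuting squares, starting with Ocneanu's solution for the tree $E_{10}$ (see \cite{Sc90,Po23}), and these come with no evident parameter to vary.

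We show that one commuting square is always enough to destroy uniqueness. By a commuting square we mean a finite dimensional nondegenerate one with connected inclusion graphs. The relative fundamental group of $N\subset M$ consists of the $s>0$ for which the amplification $(N\subset M)^s$ is isomorphic with $N\subset M$.

\begin{theoremletter}\label{thm.A}
Let $\delta>2$ and assume that the $A_\infty$ standard invariant of index $\delta^2$ arises from a commuting square. Then there is a Borel family of hyperfinite subfactors $N\subset M$, all with this standard invariant, that has the following properties.
\begin{enumerate}
\item Every member satisfies $M'\cap N^\omega=\C1$.
\item Every member has trivial relative fundamental group.
\item The members cannot be classified up to isomorphism by countable structures. In particular, they form continuum many isomorphism classes.
\end{enumerate}
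\end{theoremletter}

The hypothesis holds at $\|E_{10}\|^2$, and at every index in $(4,(5+\sqrt{13})/2)$ of an irreducible commuting square subfactor, such as those built on finite graphs in \cite{Sc90}. By \cite{BC25}, it holds for instance at $(5+\sqrt{13})/2$, $(5+\sqrt{17})/2$ and $5$. By \cite{BN26}, it holds at every $n>4$, $n\equiv4\pmod 8$, that is the order of a real Hadamard matrix. No member of our family is itself a commuting square subfactor, because in those subfactors the Jones projections of the defining tower form a nontrivial central sequence.

The commuting square only has to be exact in the limit. The precise condition, which we call having a \emph{regular model}, is given in Definition \ref{def.model}.

\begin{theoremletter}\label{thm.B}
Let $\Gamma$ be a finite connected bipartite graph with $\|\Gamma\|>2$ that has a regular model. Then the conclusions of Theorem \ref{thm.A} hold at index $\|\Gamma\|^2$.
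\end{theoremletter}

We do not prove existence at any new index. We also do not treat the $A_\infty$-subfactors that cannot be approximated by a finite graph, nor other nonamenable standard invariants.

Our subfactors are infinite products of almost biunitary matrices with summable defects, and the difficulty is to find such matrices with a uniform spectral gap. The linearized biunitarity equation has wave packet solutions of length $L$ and error $1/L$. We use them as the noise in a free stochastic differential equation. Their covariance is almost scalar, so that the second order term of the equation cancels. After a time $t$ that does not depend on $L$, the connection has moved by about $\sqrt t$, while its defect is only $O(1/L)$. Since the noise can be chosen free from all almost invariant vectors, none of them survives.

Several ingredients come from earlier work. The wave packets are a graph version of the asymptotic shift that Vergnioux found in quantum Cayley trees \cite{Ve05}, and Lemma \ref{lem.JW} is close to the estimates in \cite{VV07}. We use the stochastic calculus of \cite{BS98}. Free diffusions were used to deform von Neumann algebras in \cite{Sh09,Da14}. The principle that random matrices are free from sets with small covering numbers is taken from \cite{HJNS21,JKE24}.

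\section{Preliminaries}

Fix a finite connected bipartite graph $\Gamma$, possibly with multiple edges, of norm $\delta=q+q^{-1}$ with $q>1$. Put $d_n=(q^{n+1}-q^{-n-1})/(q-q^{-1})$. The letter $C$ and the symbol $O(\cdot)$ refer to constants that only depend on $\Gamma$. For a matrix $x$, we write $x^*_{ij}$ for $(x_{ij})^*$.

\subsection{Paths and Jones--Wenzl projections}

Edges are taken with both orientations, and a bar denotes reversal. A path $\ga$ starts at $\ga_-$ and ends at $\ga_+$. Vertices are paths of length $0$. Let $\mu$ be the Perron--Frobenius vector, normalized by $\sum\mu_a^2=1$ on each parity class, and put $\theta_\ga=\mu_{\ga_+}/\mu_{\ga_-}$.

A \emph{scalar matrix} is a complex matrix, with rows and columns indexed by the paths of two given lengths, that vanishes unless the two paths have the same endpoints. These matrices form the planar algebra of $\Gamma$ \cite{Jo00}. We write $1\ot T$ and $T\ot1$ for adding edges on the left and on the right. The cup $R$ has entries $R_{e\bar e,e_-}=\theta_e^{1/2}$, and $R_i$ is the cup in positions $i,i+1$. Let $\TL$ be the Temperley--Lieb planar subalgebra, including the two parity projections.

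The Jones--Wenzl projections $P_n\in\TL$ are real, invariant under reversal, and satisfy $R_i^*P_n=0$ and
\begin{equation}\label{eq.ptr}
\sum_e\theta_e(P_{n+1})_{\ga e,\ga'e}=\sum_e\theta_e^{-1}(P_{n+1})_{e\ga,e\ga'}=\frac{d_{n+1}}{d_n}(P_n)_{\ga\ga'}\;.
\end{equation}
A real projection in $\TL$ has \emph{degree $n$} if it is equivalent to $P_n$. Its rank is then at most $Cd_n$. The identity on paths of length $m$ is a sum of at most $2^m$ such projections. The projection $P_n\ot P_k$ is a sum of one projection of each degree $r=|n-k|,|n-k|+2,\dots,n+k$. In particular, $F_n=1\ot P_n-P_{n+1}$ has degree $n-1$.

\begin{lemma}\label{lem.JW}
For every operator matrix $x$, we have $\|F_nx\|\le\sum_{i=1}^nq^{1-i}\|R_i^*x\|$. In particular, $\|F_{n+2}(P_{n+1}\ot1)\|\le Cq^{-n}$.
\end{lemma}
\begin{proof}
Wenzl's recursion says that $F_n=\frac{d_{n-1}}{d_n}Y_n^*Y_n$, where $Y_n=R_1^*(1\ot P_n)$. Substituting the same recursion for $P_n$ gives $Y_n=P_{n-1}\bigl(R_1^*-\frac{d_{n-2}}{d_{n-1}}\,1\ot Y_{n-1}\bigr)$. Iterate and use $d_{k-1}/d_k\le q^{-1}$.
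\end{proof}

\subsection{Connections}

Let $\cN$ be a von Neumann algebra with a faithful normal finite trace $\Tr$. Let $(p_a)$ and $(p'_c)$ be commuting partitions of unity indexed by the vertices, with $p_ap'_c=0$ when $a$ and $c$ have different parity. A \emph{preconnection} is a matrix $w=(w_{ef})$ indexed by edges such that
$$w_{ef}\in p_{e_-}p'_{f_-}\,\cN\,p_{e_+}p'_{f_+}\;,\qquad ww^*=\diag(p_{e_-})\;,\qquad w^*w=\diag(p'_{f_+})\;.$$
Then $h=(\Tr(p_ap'_c))$ commutes with the adjacency matrix, and we normalize $\Tr$ so that $h\mu=h^t\mu=\mu$. In particular, $C^{-1}\le\Tr(p'_c)\le C$.

Put $(x\odot y)_{\ga\ga',\be\be'}=x_{\ga\be}y_{\ga'\be'}$. Let $w^{[n]}=w\odot\dots\odot w$ and $w^{[0]}=(p_ap'_c)$. We abbreviate the entries of $w^{[n]}$ as $w_{\ga\be}$. Define
$$\rho(w)=w^{[2]}R-Rw^{[0]}\qquad\text{and}\qquad \overline w_{\bar e\bar f}=(\theta_e/\theta_f)^{1/2}\,w_{ef}^*\;.$$
The entries of $\rho(w)$ are $\sum_{f_-=c}\theta_f^{1/2}w_{ef}(w-\overline w)_{e'\bar f}$, so that $\|w-\overline w\|\le C\|\rho(w)\|$. We call $w$ a \emph{connection} if $\rho(w)=0$. This is Ocneanu's biunitarity, and it implies that $Tw^{[n]}=w^{[m]}T$ for all $T\in\TL$.

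Let $A\subset\cN$ be the commutant of the $p'_c$, with trace $\tr(x)=\sum_c\mu_c\Tr(p'_cx)$. Note that $\tr(p_a)=\mu_a$. Put $B=\operatorname{span}\{p_a\}$ and $D=\operatorname{span}\{p_ap'_c\}$. A \emph{matrix over $A$} is indexed by paths and has entries $x_{\ga\ga'}\in p_{\ga_-}Ap_{\ga'_-}$. It is \emph{balanced} if $x_{\ga\ga'}=0$ whenever $\ga_+\ne\ga'_+$. In that case, $x\ot1$ is defined. Scalar matrices are viewed as balanced matrices over $A$. The formula
$$\al_w(x)_{ee'}=\sum_fw_{ef}\,x\,w_{e'f}^*$$
defines a homomorphism of $A$ that scales $\tr$ by $\delta$. We apply it entrywise to matrices, adding an edge on the left. The balanced matrix $R_w=w^{[2]}R\,(w^{[0]})^*$ satisfies $\|R_w-R\|=\|\rho(w)\|$ and
\begin{equation}\label{eq.cup}
\al_w^2(x)R_w=R_wx\;,\qquad R_w^*R_w=\delta\;,\qquad \al_w(R_w^*)(R_w\ot1)=1\;.
\end{equation}
The adjoint of $\al_w$ with respect to $\tr$ is $\al_w^*(x)=\sum\theta_f^{-1}w_{ef}^*\,x_{ee'}\,w_{e'f}$. For a connection, this equals $R^*\al_w(x)R$.

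\begin{definition}\label{def.model}
For paths $\ga,\ga'$, define the scalar matrix
$$\sE_{\ga\ga'}(w)=\bigl(\Tr(w_{\ga\be}^*w_{\ga'\be'})/\Tr(p'_{\be_+})\bigr)_{\be,\be'}\;.$$
A connection is \emph{regular} if all $\sE_{\ga\ga'}(w)$ belong to $\TL$. A \emph{regular model} for $\Gamma$ is a sequence of preconnections $w_k$ on finite dimensional Hilbert spaces $H_k$ such that $\|\rho(w_k)\|_2\to0$ and $\dist(\sE_{\ga\ga'}(w_k),\TL)\to0$ for all $\ga,\ga'$.
\end{definition}

Taking paths of length $0$, we see that a regular connection has $\Tr(p_ap'_c)=\mu_a\mu_c$ for all $a,c$ of the same parity.

\subsection{Infinite products}\label{sec.prod}

Let $w_1,w_2,\dots$ be preconnections on finite dimensional spaces $H_1,H_2,\dots$. The matrix product $W_j=w_1\cdots w_j$, in which entries are multiplied by the tensor product, is a preconnection on
$$H^{(j)}=\bigoplus\; p_{a_0}p'_{a_1}H_1\ot\dots\ot p_{a_{j-1}}p'_{a_j}H_j\;.$$
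The associated algebras form a trace preserving tower $A_1\subset A_2\subset\cdots$, on which the $\al_{W_j}$ are compatible. Denote the limit by $(\cA,\al)$. Let $M$ be the algebra of matrices $(x_{ef})$ over $\cA$ with $e_-,f_-$ even, and let $N\subset M$ be the image under $\al$ of the odd part of $\cA$. Define $N_j\subset M_j$ in the same way from $A_j$. Each $N_j\subset M_j$ has inclusion graph $\Gamma$ and carries the Markov trace $\tau$.

Two steps of the basic construction turn a commuting square into a connection $u$ for its inclusion graph. The commuting square subfactor is then an amplification of the product of $u,u,\dots$ (see \cite[Chapter 11]{EK98}).

\begin{lemma}\label{lem.prod}
If $(w_j)$ is a regular model and $\sum_j\|\rho(w_j)\|_2<\infty$, then $N\subset M$ is a hyperfinite $A_\infty$-subfactor of index $\delta^2$. Conversely, if all $w_j$ are connections and $N\subset M$ is an $A_\infty$-subfactor, then $(W_j)$ is a regular model.
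\end{lemma}
\begin{proof}
We have $\|R_{W_{j+1}}-R_{W_j}\|_2\le C\|\rho(w_{j+1})\|_2$. So the bounded sequence $R_{W_j}$ has a limit $R_\infty$, which satisfies \eqref{eq.cup} on $\cA$. Thus $\al$ defines a self-dual bimodule. We must decide when all intertwiners $T$, meaning $\al^m(x)T=T\al^n(x)$ for all $x\in\cA$, are linear combinations of diagrams in $R_\infty$. For $m=n=0$, this says that $N$ and $M$ are factors.

The intertwiners of $A_j$ are the matrices $W_j^{[m]}\,t\,(W_j^{[n]})^*$ with $t$ scalar. The orthogonal projection of the $(\ga,\ga')$ matrix unit onto this space is given by $t=\sE_{\ga\ga'}(W_j)$.

Let $T$ be an intertwiner of $\cA$ and let $t_j$ correspond to $E_{A_j}(T)$. Martingale convergence gives $\|t_j-w_{j+1}^{[m]}\,t_{j+1}\,(w_{j+1}^{[n]})^*\|_2\to0$. Hence $t_{j+1}-\sum(t_j)_{\ga\ga'}\sE_{\ga\ga'}(w_{j+1})\to0$. For a regular model, we get $\dist(t_j,\TL)\to0$, and this proves the first statement. The second one holds because the projections onto the matrices that intertwine $A_j$ decrease to the projection onto the intertwiners of $\cA$.
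\end{proof}

\section{A Brownian deformation of connections}\label{sec.BM}

In this section, $\cN$ is a II$_1$ factor and $\cN_0\subset\cN$ is a von Neumann subalgebra that contains a regular connection $u$. We assume that $\cN$ contains a countable free family of circular Brownian motions that is free from $\cN_0$. Cutting and rescaling them, we get for every vertex $a$ and every path $\la$ of length $2$ a process $\zeta_{a\la}(t)\in p_ap'_{\la_+}\cN p_ap'_{\la_-}$. For $x$ in the past, the only nonzero It\^o products are
\begin{equation}\label{eq.ito}
\dd\zeta_{a\la}\,x\,\dd\zeta_{a\la}^*=\frac{\Tr(xp_ap'_{\la_-})}{\mu_a\mu_{\la_-}}\,p_ap'_{\la_+}\,\dd t\;,\qquad
\dd\zeta_{a\la}^*\,x\,\dd\zeta_{a\la}=\frac{\Tr(xp_ap'_{\la_+})}{\mu_a\mu_{\la_-}}\,p_ap'_{\la_-}\,\dd t\;.
\end{equation}
Put $\zeta_\la=\sum_a\zeta_{a\la}$. Let $\cB_t\subset A$ be the von Neumann algebra generated by $B$ and all elements
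$$\sum_{\be,\la}u_{\ga,\be\la}\,\zeta_\la(s)\,u_{\ga'\be}^*\qquad\text{with }s\le t\text{ and }|\ga|=|\ga'|+2\;.$$
It is stable under taking entries of $\al_u$, and hence under $\al_u^*$.

Given a projection $F\in\TL$, we say that a matrix $T$ has \emph{type $F$} if $T=Xu^{[k]}F$ for a balanced matrix $X$ over $\cB_t$. The degree of $F$ is then also called the degree of $T$. If $v$ is a balanced matrix over $\cB_t$ and $w=vu$, then $w^{[k]}F$ and $\overline w^{[k]}F$ have type $F$. Indeed, $w^{[2]}=(v\ot1)\al_u(v)u^{[2]}$, and so on, while the entries of $\overline wu^*$ belong to the range of $\al_u^*$ on matrices over $\cB_t$.

\begin{lemma}\label{lem.schur}
We have $E_{\cN_0}(\cB_t)=B$. Let $x\in\cB_t$. If $T$ and $T'$ have different degrees, then $\Tr(T_{\ga\be}^*\,x\,T'_{\ga'\be'})=0$. If both have the same type $F$, of degree $n$, then
\begin{equation}\label{eq.schur}
\Tr(T_{\ga\be}^*\,x\,T'_{\ga'\be'})=d_n^{-1}\,\mu_{\be_+}\,F_{\be\be'}\,\tr\bigl(x\,(T'T^*)_{\ga'\ga}\bigr)\;.
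\end{equation}
\end{lemma}
\begin{proof}
By the free Wick formula, the expectation of a product of generators is a sum over noncrossing pairings. Each term is computed by repeatedly contracting two adjacent $\zeta$'s. Between them stands an element $u^*_{\ga\be}\,y\,u_{\ga'\be'}$ with $y\in B$. By \eqref{eq.ito} and regularity, the contraction places an element of $\TL$ between some $u^{[k]}$ and some $(u^{[l]})^*$. Since $u$ intertwines $\TL$, the result belongs to $B$. This proves the first statement.

It follows that the matrix $\bigl(\mu_{\be_+}^{-1}\Tr(T_{\ga\be}^*xT'_{\ga'\be'})\bigr)_{\be,\be'}$ belongs to $F\,\TL\,F'$, where $F,F'$ are the types. So it is zero if the degrees differ. If $F=F'$, it is a multiple of $F$ on the parity class of $\ga_-$. We find the multiple by taking $\be=\be'$, multiplying by $\mu_{\be_-}\mu_{\be_+}$ and summing.
\end{proof}

For $T$ of degree $n$, put $\widehat T_{\ga\be}=(d_n/\mu_{\ga_-}\mu_{\be_+})^{1/2}\,T_{\ga\be}$. By \eqref{eq.schur}, the Gram matrix of these vectors in $L^2(\cN,\Tr)$ has norm at most $\|T\|^2$.

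For a stochastic differential $\dd Z$, denote by $\ito{\dd Z}$ the smallest $r$ such that
$$\dd Z\,y\,\dd Z^*\le r^2\tr(y)\,\dd t\qquad\text{and}\qquad\dd Z^*\,y\,\dd Z\le r^2\tr(y)\,\dd t$$
for all positive $y\in\cB_t$. For a matrix, take the maximum over the entries. We only do so for matrices of bounded size. This is a seminorm. It is bounded under multiplication by elements of $\cB_t$, and $\|\dd Z\,\dd Z'\|\le C\ito{\dd Z}\,\ito{\dd Z'}\,\dd t$.

When $w=vu$ with $v$ unitary, we also have $\ito{\al_w(\dd Z)}\le C\ito{\dd Z}$. Indeed, the positive matrix $(w_{ef}^*\,y\,w_{ef'})_{f,f'}$ is dominated by $C$ times the diagonal matrix with constant entry $\sum_f\theta_f^{-1}w^*_{ef}\,y\,w_{ef}$, and this entry belongs to $\cB_t$ and has trace at most $C\tr(y)$.

The next lemma is a variant of \cite[Theorem 3.2.1]{BS98}.

\begin{lemma}\label{lem.BG}
If $Z_t\in\cB_t$ is a stochastic integral with $\ito{\dd Z}\le r$, then $\|Z_t\|\le Cr\sqrt t$.
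\end{lemma}
\begin{proof}
We may assume that $Z$ is self-adjoint and $r=1$. The It\^o formula gives
$$\tfrac{\dd}{\dd t}\tr(Z^{2n})\le Cn\sum_{i+j=2n-2}\tr(|Z|^i)\tr(|Z|^j)\;.$$
Bound odd moments by the Cauchy--Schwarz inequality and use $\sum_{i+j=m}(i+1)^{-2}(j+1)^{-2}\le C(m+1)^{-2}$. By induction, $\tr(Z_t^{2n})\le\tr(1)(Kt)^n(n+1)^{-2}$ for a constant $K$ that only depends on $\Gamma$.
\end{proof}

Let $T$ and $T'$ be square matrices indexed by the paths of length $k+2$ and $k$, respectively. For paths $\ka$ of length $2$, put
$$\Lambda(T,T')_\ka=\sum_{\ga,\be,\la}\theta_\ga\,T_{\ka\ga,\be\la}\,\dd\zeta_\la\,T'^*_{\ga\be}\;.$$
Suppose that $T,T'$ have types $F,F'$ and degrees $m,m'$. Write $\widetilde F_{\be\be'}=\sum_\la\theta_\la F_{\be\la,\be'\la}$. For $y\in\cB_t$, formulas \eqref{eq.ito} and \eqref{eq.schur} give
\begin{equation}\label{eq.cov}
\begin{split}
\Lambda_\ka\,y\,\Lambda_{\ka'}^*&=\frac{\dd t}{d_{m'}}\sum_{\ga,\ga'}\frac{\theta_\ga\theta_{\ga'}}{\mu_{\ga_+}}\,\tr\bigl(y\,(T'T'^*)_{\ga'\ga}\bigr)\,\bigl(T(F'\ot1)T^*\bigr)_{\ka\ga,\ka'\ga'}\;,\\
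\Lambda_\ka^*\,y\,\Lambda_{\ka'}&=\frac{\dd t}{d_m}\sum_{\ga,\ga'}\frac{\theta_\ga\theta_{\ga'}}{\mu_{\ga_+}}\,\tr\bigl(y\,(TT^*)_{\ka'\ga',\ka\ga}\bigr)\,\bigl(T'\widetilde FT'^*\bigr)_{\ga\ga'}\;.
\end{split}
\end{equation}
These expressions are monotone in the two positive matrices that occur in them. If $T'=P_kT'$ and $m,m'\ge k-2$, the bound $\operatorname{rank}P_k\le Cd_k$ therefore implies that
\begin{equation}\label{eq.bound}
\ito{\Lambda(T,T')}\le C\,\|T\|\,\|T'\|\,\|F(F'\ot1)\|\;.
\end{equation}
By Lemma \ref{lem.schur}, in a sum of terms $\Lambda(T_n,T'_n)$ where the $T_n$ have distinct degrees and the $T'_n$ have distinct degrees, there are no cross terms. The bounds \eqref{eq.bound} then add up in squares.

We now define the noise. Fix an integer $L$ and numbers $\chi_n\ge0$, supported on $L\le n\le2L$, with $\sum\chi_n^2=1$ and $\sum(\chi_n-\chi_{n-1})^2\le C/L^2$. Given a balanced matrix $v=(v_{ef})$ over $\cB_t$, put $w=vu$ and $U_n=P_nw^{[n]}P_n$. Define balanced matrices indexed by edges by
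$$(\dd g_n)_{ef}=\theta_f^{-1/2}\Lambda(U_{n+2},U_n)_{e\bar f}\;,\qquad\dd g=\sum_n(-1)^n\chi_n\,\dd g_n\;,\qquad\dd b=\dd g+\dd g^*\;.$$
Note that $(\dd g_n\ot1)R=\Lambda(U_{n+2},U_n)$.

\begin{lemma}\label{lem.noise}
Assume that $v$ is unitary and $\|\rho(w)\|\le1/L$. Then the following hold.
\begin{enumerate}
\item We have $\ito{\dd b}\le C$ and $R^*(\dd b\ot1)R=0$.
\item Both $\dd g\,\dd g^*$ and $\dd g^*\dd g$ are equal to $(q^2/\delta+O(1/L))\,\dd t$.
\item We have $\ito{(\dd b\ot1+\al_w(\dd b))R_w}\le C/L$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $\al=\al_w$. The matrices $w^{[n]}R_i-R_iw^{[n-2]}$ and $R_i^*w^{[n]}-w^{[n-2]}R_i^*$ have norm at most $1/L$. So Lemma \ref{lem.JW} gives
\begin{equation}\label{eq.leak}
\|F_nw^{[n+1]}P_{n+1}\|\le C/L\qquad\text{and}\qquad\|P_{n+1}w^{[n+1]}F_n\|\le C/L\;.
\end{equation}
Since $1-P_n=\sum_{k<n}1\ot F_k$, the same argument gives, for $n\le2L+2$,
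\begin{equation}\label{eq.frame}
(1-C/L)P_n\le U_nU_n^*\le P_n\;.
\end{equation}

Statement 1 follows from \eqref{eq.bound} and $R_1^*P_{n+2}=0$. For statement 2, use \eqref{eq.cov} with $y=1$. By \eqref{eq.frame}, we may replace $U_kU_k^*$ by $P_k$ up to a factor $1+O(1/L)$. Then \eqref{eq.ptr} evaluates both $\dd g_n\,\dd g_n^*$ and $\dd g_n^*\,\dd g_n$ as $d_{n+2}(\delta d_n)^{-1}\dd t$. Finally, $d_{n+2}/d_n=q^2+O(q^{-2n})$.

We prove statement 3. Directly from the definitions,
$$\al(\dd g_n)R=\Lambda(w\odot U_{n+2},\,w\odot U_n)\;.$$
Put $T=w\odot U_{n+2}=(1\ot P_{n+2})w^{[n+3]}(1\ot P_{n+2})$. Since $T=(1\ot1\ot P_{n+1})T$, we may replace the second argument by $T'=P_{n+1}w^{[n+1]}(1\ot P_n)$. Now decompose
$$T=U_{n+3}+F_{n+2}w^{[n+3]}P_{n+3}+TF_{n+2}\qquad\text{and}\qquad T'=U_{n+1}+T'F_n\;.$$
The first summands yield $(\dd g_{n+1}\ot1)R$. Each of the five other terms has seminorm at most $C/L$ by \eqref{eq.bound}. For $\Lambda(TF_{n+2},U_{n+1})$, this uses the last statement of Lemma \ref{lem.JW}, and for the other four it uses \eqref{eq.leak}. Summing over $n$ in squares, we find that
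$$(\dd g\ot1+\al(\dd g))R=\sum_n(-1)^n(\chi_n-\chi_{n-1})(\dd g_n\ot1)R$$
up to an error of seminorm $C/L$. So $\ell=(\dd g\ot1+\al(\dd g))R_w$ satisfies $\ito\ell\le C/L$.

To treat $\dd g^*$, note that by \eqref{eq.cup},
$$\al(\ell^*)(R_w\ot1)=\dd g^*+\al(R_w^*)\bigl(\al(\dd g^*)R_w\ot1\bigr)\;.$$
The left side has seminorm at most $C/L$. Up to the same error, we may replace $R_w$ by $R$ on the right. The result is $(1\ot R^*)(\ell'\ot1)$, where $\ell'=(\dd g^*\ot1+\al(\dd g^*))R$. Its entries are those of $\ell'$ multiplied by fixed nonzero constants.
\end{proof}

Consider the stochastic differential equation
\begin{equation}\label{eq.sde}
\dd v=\bigl(i\,\dd b-\tfrac12\,\dd b\,\dd b\bigr)v\;,\qquad v_0=1\;,
\end{equation}
where $\dd b$ is computed from the current value of $v$. The coefficients are polynomials in the entries of $v$ and $u$, their adjoints, and traces of such polynomials. Picard iteration in operator norm \cite{BS98} provides a norm continuous local solution, which is a balanced matrix over $\cB_t$. It is unitary by the It\^o formula, and hence exists for all $t$. Put $w_t=v_tu$ and $b_t=\int_0^t\dd b$.

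\begin{proposition}\label{prop.flow}
There is a $t_0>0$, independent of $L$, such that for all $t\le t_0$,
$$\|\rho(w_t)\|\le C\sqrt t/L\le1/L\;,\qquad\|b_t\|\le C\sqrt t\;,\qquad\|v_t-1-ib_t\|\le Ct\;.$$
\end{proposition}
\begin{proof}
Write $\be_1=\dd b\ot1$, $\be_2=\al_{w_t}(\dd b)$ and $\ell=(\be_1+\be_2)R_{w_t}$. The It\^o formula gives
$$\dd R_{w_t}=\bigl(i(\be_1+\be_2)-\tfrac12\be_1^2-\tfrac12\be_2^2-\be_1\be_2\bigr)R_{w_t}=i\ell-\be_1\ell+\tfrac12(\be_1^2-\be_2^2)R_{w_t}\;.$$
As long as $\|\rho(w_t)\|\le1/L$, Lemma \ref{lem.noise} applies. It gives $\ito\ell\le C/L$. It also shows that $\be_1^2$ and $\be_2^2$ are both within $C\,\dd t/L$ of the same scalar. So the drift has norm at most $C/L$, and Lemma \ref{lem.BG} yields $\|\rho(w_t)\|\le C(\sqrt t+t)/L$. Choose $t_0\le1$ with $C(\sqrt{t_0}+t_0)<1$. By continuity, the estimate holds on all of $[0,t_0]$.

Lemma \ref{lem.BG} next gives $\|b_t\|\le C\sqrt t$ and $\|v_t-1\|\le C\sqrt t$. Applying it once more, to $\int\dd b\,(v-1)$, gives the last inequality.
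\end{proof}

\section{Almost connections with a spectral gap}

A \emph{coefficient system} $\Sigma$ consists of a finite dimensional Hilbert space $\cK=\bigoplus\cK_{aa'}$ and operators $\Sigma_{ef}:\cK_{e_+f_+}\to\cK_{e_-f_-}$ such that both matrices
\begin{equation}\label{eq.coef}
(\theta_e^{-1/2}\Sigma_{ef})_{e,f}\qquad\text{and}\qquad(\theta_f^{-1/2}\Sigma_{ef})_{f,e}
\end{equation}
are contractions. Then $\Sigma^\dagger_{\bar e\bar f}=(\theta_e\theta_f)^{-1/2}\Sigma_{ef}^*$ is again a coefficient system.

Put $\cK\boxtimes A=\bigoplus\cK_{aa'}\ot p_aAp_{a'}$, with the norm $\|\cdot\|_2$ coming from $\tr$. For $y=\sum\xi_i\ot y_i$ with $(\xi_i)$ orthonormal, let $\|y\|_\infty^2$ be the maximum of $\|\sum y_iy_i^*\|$ and $\|\sum y_i^*y_i\|$. Given a preconnection $w$, define
$$\Psi_w(y)=\delta^{-1}\sum_{e,f}(\Sigma_{ef}\ot1)\,\al_w(y)_{ef}\;.$$
We have $\Psi_w=J^*I_w$, where the isometry $I_w=\delta^{-1/2}\al_w$ and the contraction $Jz=\delta^{-1/2}(\Sigma_{ef}^*z)_{e,f}$ take values in the Hilbert space of matrices $(x_{ef})$ with $x_{ef}\in\cK_{e_+f_+}\ot p_{e_-}L^2(A)p_{f_-}$. Balanced matrices act on this space on the left and on the right. The operator $\Psi_w$ preserves $\cK\boxtimes B$. By the formula for $\al_w^*$, its adjoint is within $C\|\rho(w)\|$ of the operator that $w$ defines with $\Sigma^\dagger$.

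\begin{theorem}\label{thm.gap}
Assume that $\Gamma$ has a regular model. There is a $\sigma\in(0,1)$ with the following property. For all $K$ and $\eps>0$, there are a finite dimensional space $H$, an integer $r\ge K$, and preconnections $w^i$ on $H\ot\C^{r+i}$, for $0\le i\le r$, such that:
\begin{enumerate}
\item Every $w=w^i$ satisfies $\|\rho(w)\|_2\le\eps$, and $\dist(\sE_{\ga\ga'}(w),\TL)\le\eps$ for $|\ga|,|\ga'|\le K$.
\item For every $w=w^i$, every coefficient system with $\dim\cK\le K$ and all $y,z\in\cK\boxtimes A$,
$$\bigl|\langle\Psi_wy,z\rangle-\langle\Psi_wE_By,E_Bz\rangle\bigr|\le(1-\sigma)\|y-E_By\|_2\,\|z-E_Bz\|_2+\eps\|y\|_\infty\|z\|_\infty\;.$$
\item We have $\|w^{i+1}-w^i\|_2\le\eps$, where $w^i$ is extended by zero.
\end{enumerate}
\end{theorem}

We first show that the noise of Section \ref{sec.BM} is far from commuting with anything in $\cN_0\ominus D$.

\begin{lemma}\label{lem.comm}
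In the setting of Proposition \ref{prop.flow}, let $L\ge1/t$. Let $z\in\cK\boxtimes L^2(A\cap\cN_0)$ with $\|z\|_2\le1$, and put $x=Jz$. Then
$$\|[b_t,x]\|_2^2\ge\frac{2q^2t}{\delta}\Bigl(\bigl(1-\tfrac2\delta\bigr)\|z-E_Dz\|_2^2-\bigl(\|z\|_2^2-\|x\|_2^2\bigr)-C\sqrt t\Bigr)\;.$$
\end{lemma}
\begin{proof}
We may assume that $t$ is small. By the It\^o isometry, $\|[b_t,x]\|_2^2\ge\int_0^t\|[\dd g,x]\|_2^2$. In view of Lemma \ref{lem.noise}.2, it suffices to prove at every time $s\le t$ that
\begin{equation}\label{eq.cross}
|\langle x\,\dd g,\dd g\,x\rangle|\le(1+C\sqrt t)\,\frac{q^2}\delta\Bigl(\|E_Dz\|_2^2+\frac2\delta\|z-E_Dz\|_2^2\Bigr)\dd s\;.
\end{equation}
Everything commutes with the $p'_c$. So we fix $c$, only use column paths $\be$ with $\be_-=c$, and compute norms with $\Tr$. We drop the factor $\dd s$.

By \eqref{eq.ito}, the differentials $\sum y\,\dd\zeta_{a\la}\,y'$ can be viewed as vectors in $\bigoplus_{a,\la}L^2(\cN)\ot L^2(\cN)$. In this picture,
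\begin{equation}\label{eq.legs}
\Lambda(U_{n+2},U_n)_\ka=(d_nd_{n+2})^{-1/2}\sum_{\ga,\be,\la}(\mu_{\ka_-}\theta_\ga\,\mu_{\la_+})^{1/2}\;(\widehat U_{n+2})_{\ka\ga,\be\la}\ot(\widehat U_n)_{\ga\be}^*\;.
\end{equation}
Let $\Pi_k$ be the projection onto the span of the entries of $U_k$, and $\Pi'_k$ the projection onto the span of their adjoints. By \eqref{eq.schur} and \eqref{eq.frame}, the Gram matrix of the entries of $\widehat U_k$ lies between $(1-C/L)P_k\ot P_k$ and $P_k\ot P_k$. Put
$$a_{kn}(z)=\frac1{d_kd_n}\sum_{\ga,\be,\ga',\be'}\mu_{\ga_+}\mu_{\be_+}\bigl|\langle z(\widehat U_n)_{\ga\be},(\widehat U_k)_{\ga'\be'}\rangle\bigr|^2\;,$$
where we also sum over the components of $z$ in $\cK$.

The two conditions \eqref{eq.coef} remove $\Sigma$ from the following estimates. We then insert \eqref{eq.legs}, and in the second line we sum over $\ka$ and $\la$ by means of \eqref{eq.ptr}:
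\begin{align*}
\|(\Pi_{m+2}\ot1)(x\,\dd g_n)\|_2^2&\le\frac1\delta\sum_\ka\theta_\ka\|(\Pi_{m+2}\ot1)(z\Lambda(U_{n+2},U_n)_\ka)\|_2^2\le\bigl(1+\tfrac CL\bigr)\frac{d_{m+2}}{\delta d_n}\,a_{m+2,n+2}(z)\;,\\
\|(1\ot\Pi'_n)(\dd g_m\,x)\|_2^2&\le\frac1\delta\sum_\ka\|(1\ot\Pi'_n)(\Lambda(U_{m+2},U_m)_\ka\,z)\|_2^2\le\bigl(1+\tfrac CL\bigr)\frac{d_{m+2}d_n}{\delta d_m^2}\,a_{nm}(z^*)\;.
\end{align*}
Since $\dd g_m\,x$ is fixed by $\Pi_{m+2}\ot1$ and $x\,\dd g_n$ is fixed by $1\ot\Pi'_n$, it follows that
\begin{equation}\label{eq.nm}
|\langle x\,\dd g_n,\dd g_m\,x\rangle|\le(1+C/L)\,\frac{q^2}\delta\,a_{m+2,n+2}(z)^{1/2}\,a_{nm}(z^*)^{1/2}\;.
\end{equation}

To estimate $a_{kn}$, put $T=U_n\odot(P_k\overline w^{[k]}P_k)$. For $k\le2L+2$, Proposition \ref{prop.flow} gives $\|T\|\le(1+C\sqrt t/L)^k\le1+C\sqrt t$. Rewriting the adjoint entries of $U_k$ in terms of $\overline w$, we get
$$a_{kn}(z)=\sum_{\ga,\be}(\mu_{\ga_-}\mu_{\be_+})^{-1}|\Tr(zT_{\ga\be})|^2\;.$$
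Split $T$ according to the decomposition of $P_n\ot P_k$ into projections of degree $r$. Let $\cH_r$ be the closed span of the entries of all matrices of degree $r$. These spaces are mutually orthogonal by Lemma \ref{lem.schur}. The Gram matrix bound that follows that lemma gives
$$a_{kn}(z)\le(1+C\sqrt t)\sum_rd_r^{-1}\|P_{\cH_r}z^*\|_2^2\;,\qquad r=|n-k|,|n-k|+2,\dots,n+k\;.$$
Given $r$ and one of the indices $n,k$, at most $r+1$ values of the other index contribute. Moreover, $(r+1)/d_r\le2/\delta$ for $r\ge1$. Also $P_{\cH_0}=E_D$ on $L^2(\cN_0)$, because $\cH_0$ is spanned by $\cB_sD$ and $E_{\cN_0}(\cB_s)=B$. Summing \eqref{eq.nm} against $\chi_n\chi_m$ and using the Cauchy--Schwarz inequality, we obtain \eqref{eq.cross}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.gap}]
Let $u_k$ be a regular model on $H_k$. After taking multiples, we may assume that $n_k=\dim H_k\ge k$. Put $\cN=\prod_\omega B(H_k)$. Then $u=(u_k)$ is a regular connection. Write $\Psi=\Psi_u$ and $I=I_u$. Fix a countable set of coefficient systems that is dense in every dimension and stable under $\dagger$. Fix $r_0$ with $4/\delta^2<r_0<1$.

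\medskip\noindent{\bf Step 1: there are few almost invariant vectors.}
A product of $m$ factors $\Psi$ or $\Psi^*$ has the form
$$y\mapsto\delta^{-m}\sum_{\ga,\ga',\be}\Sigma_{\ga\ga'}\ot u_{\ga\be}\,y\,u_{\ga'\be}^*\;,$$
where the matrix $(\Sigma_{\ga\ga'})$ has norm at most $C$ by \eqref{eq.coef}. Consider the same product for $u_k$. As $k\to\omega$, its Hilbert--Schmidt norm divided by $n_k$ is asymptotically at most $C\delta^{-m}\|\sum\Sigma_{\ga\ga'}\ot u_{\ga\be}\ot u^*_{\ga'\be}\|_2$.

Write the identity on the index $\be$ as a sum of at most $2^m$ projections $F$ that have a degree. By \eqref{eq.schur}, a projection of degree $n$ contributes a term of squared norm at most
$$Cd_n^{-2}\,\operatorname{rank}(F)\,\|F(\Sigma_{\ga\ga'})F\|_{\mathrm{HS}}^2\le C\dim\cK\;.$$
So the normalized Hilbert--Schmidt norm is asymptotically at most $C(\dim\cK)^{1/2}(2/\delta)^m$. This holds for every $m$ and every $\omega$. Hence $\Psi_{u_k}^*\Psi_{u_k}$ has only $o(n_k^2)$ eigenvalues in $[r_0,1]$.

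By a diagonal argument, we find self-adjoint subspaces $\cL_k\subset B(H_k)$ with $\dim\cL_k=o(n_k^2)$ such that, for every $\Sigma$ in our countable set and all large $k$, the corresponding eigenvectors belong to $\cK\ot\cL_k$.

\medskip\noindent{\bf Step 2: the choice of the noise.}
Let $\cN_0$ be generated by $u$ and by all elements $(f(\xi_k))_k$, where $f$ is a bounded Lipschitz function and $\xi_k\in\cL_k$ is a $\|\cdot\|_2$-bounded sequence of self-adjoint elements. We claim that a sequence of independent Ginibre matrices almost surely defines a free circular family that is free from $\cN_0$.

Fix a word and a tolerance. For fixed $\xi_k$, Voiculescu's asymptotic freeness theorem \cite{Vo98} and Gaussian concentration show that the trace of the word deviates from its free value with probability at most $\exp(-cn_k^2)$, for some $c>0$. Here the Ginibre matrices are truncated at norm $3$, which almost surely changes only finitely many of them. A ball in $\cL_k$ has nets of cardinality $\exp(o(n_k^2))$, and $f$ is Lipschitz for $\|\cdot\|_2$. The claim follows from a union bound and the Borel--Cantelli lemma.

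We build Brownian motions from this family, and are then in the setting of Section \ref{sec.BM}.

\medskip\noindent{\bf Step 3: the gap.}
We prove that for a small enough $t>0$, depending only on $\Gamma$, and for all $L\ge t^{-2}$,
\begin{equation}\label{eq.gap}
|\langle\Psi_{w_t}y,z\rangle|\le(1-t^2)\|y\|_2\|z\|_2\qquad\text{for all $\Sigma$ and all }y,z\perp\cK\boxtimes B\;.
\end{equation}
By continuity, we may take $\Sigma$ in the countable set and $y,z$ bounded. Suppose that $y,z$ are unit vectors with $\operatorname{Re}\langle\Psi_{w_t}y,z\rangle\ge1-t^2$. Since $\|v_t-1\|\le C\sqrt t$, we have $\|Iy-Jz\|_2\le C\sqrt t$, and hence $\operatorname{Re}\langle\Psi y,z\rangle\ge1-Ct$.

By \eqref{eq.schur}, we have $E_D(\al_u(p_a\xi))=\al_u(p_a)\,\mathsf P\xi$ for $\xi\in\operatorname{span}\{p'_c\}$, where $\mathsf P$ is the Markov operator with transition probabilities $\theta_f/\delta$. As $\Gamma$ is finite and connected, $E_D\Psi E_D$ therefore has norm at most $1-c_1$ on $\cK\boxtimes(D\ominus B)$, with $c_1>0$ depending only on $\Gamma$. For small $t$, one of $y,z$ thus has distance at least $c_1/4$ from $\cK\boxtimes D$. Replacing $(y,z,\Sigma)$ by $(z,y,\Sigma^\dagger)$ costs at most $C\|\rho(w_t)\|\le Ct^2$. So we may assume that
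$$\|z-E_Dz\|_2\ge c_1/4\qquad\text{and}\qquad\|I_{w_t}y-Jz\|_2\le Ct\;.$$

Let $\varphi$ be the continuous function that vanishes on $[0,r_0]$, is affine on $[r_0,1]$ and has $\varphi(1)=1$. Put
$$y_0=\varphi(\Psi^*\Psi)y\;,\qquad z_0=\Psi y_0\;,\qquad x=Jz_0\;,\qquad Z=[b_t,x]\;.$$
By Steps 1 and 2, the components of $y_0$ and $z_0$ belong to $L^2(\cN_0)$. The inequality $\operatorname{Re}\langle Iy,Jz\rangle\ge1-Ct$ shows that $\|y-y_0\|_2$, $\|z-z_0\|_2$ and $\|Iy_0-x\|_2$ are $O(\sqrt t)$, and that $\|z_0\|_2^2-\|x\|_2^2\le Ct$. So Lemma \ref{lem.comm} gives, for small $t$,
\begin{equation}\label{eq.lower}
\|Z\|_2^2\ge c_2t\;,
\end{equation}
with $c_2>0$ depending only on $\Gamma$. We also have $\|Z\|_2\le C\sqrt t$. Expanding $I_{w_t}y=v_t(Iy)v_t^*$ by Proposition \ref{prop.flow}, we get
\begin{equation}\label{eq.expand}
\|Iy-Jz+iZ\|_2\le Ct\;.
\end{equation}

We claim that $I^*Z$ and $J^*Z$ are $O(t)$. For the first one, expand $R_{w_t}=(v_t\ot1)\al_u(v_t)R$ to obtain $(b_t\ot1+\al_u(b_t))R=O(t)$. Multiply by $R^*$ and use $R^*(b_t\ot1)R=0$. This gives $\|\al_u^*(b_t)\|\le Ct$. Hence
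$$I^*Z=I^*[b_t,Iy_0]+O(t)=\delta^{-1}[\al_u^*(b_t),y_0]+O(t)=O(t)\;.$$

For the second one, let $1-\Delta$ be the product of the first matrix in \eqref{eq.coef} and its adjoint, so that $0\le\Delta\le1$. Then
$$J^*(b_t\,Jz_0)=\delta^{-1}\sum_{e,e'}(\theta_e\theta_{e'})^{1/2}\bigl((1-\Delta)_{ee'}\ot(b_t)_{ee'}\bigr)z_0\;.$$
The identity matrix contributes a multiple of $\sum_e\theta_e(b_t)_{ee}=R^*(b_t\ot1)R=0$. The contribution of $\Delta$ is $O(t)$, because $\|b_t\|\le C\sqrt t$ and
$$\delta^{-1}\sum_e\theta_e\langle\Delta_{ee}z_0,z_0\rangle=\|z_0\|_2^2-\|x\|_2^2\le Ct\;.$$
The term $J^*((Jz_0)b_t)$ is treated in the same way, with the second matrix in \eqref{eq.coef}. This proves the claim.

Since $E_{\cN_0}(b_t)=0$, the vector $Z$ is orthogonal to $Iy_0-Jz_0$. Therefore
$$\langle Iy-Jz,Z\rangle=\langle y-y_0,I^*Z\rangle-\langle z-z_0,J^*Z\rangle=O(t^{3/2})\;.$$
Pairing \eqref{eq.expand} with $Z$ now gives $\|Z\|_2^2\le Ct^{3/2}$. For small $t$, this contradicts \eqref{eq.lower}. So \eqref{eq.gap} holds. We fix such a $t$ and put $\sigma=t^2$.

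\medskip\noindent{\bf Step 4: back to matrices.}
Let $K$ and $\eps$ be given. The operator $\Psi_{w_t}$ preserves $\cK\boxtimes B$, and its adjoint does so up to $C/L$. For $L$ large, \eqref{eq.gap}, Proposition \ref{prop.flow} and Lemma \ref{lem.schur} show that $w_t$ satisfies statements 1 and 2 with $\eps/2$ in place of $\eps$. These statements are stable under changes of $v_t$ that are small in $\|\cdot\|_2$.

Apply the above to $u_k\ot1$ on $H_k\ot\C^m$, for all $m$ with $k\le m\le2k$. As Ginibre matrices, use the normalized compressions of a single family on $H_k\ot\C^{2k}$. The union bound in Step 2 covers all these $m$ at once. The joint distribution of $u$ and the circular family does not depend on the choice of $m=m(k)$.

Choose a matrix of $*$-polynomials in these elements that is very close to $v_t$ in $\|\cdot\|_2$. Let $v_{k,m}$ be a balanced unitary that is nearest to its value on $H_k\ot\C^m$. For every choice of $m(k)$, the element $(v_{k,m(k)})_k$ is very close to $v_t$. The coefficient systems of dimension at most $K$ form a compact set. So for $\omega$-almost every $k$, all the preconnections $v_{k,m}(u_k\ot1)$ satisfy 1 and 2.

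The values of the polynomials for $m$ and $m+1$ differ by $o(1)$ in $\|\cdot\|_2$, which gives 3. Take $H=H_k$ and $r=k$.
\end{proof}

\section{Proof of Theorems \ref{thm.A} and \ref{thm.B}}

By Lemma \ref{lem.prod}, Theorem \ref{thm.A} is a special case of Theorem \ref{thm.B}. So assume that $\Gamma$ has a regular model.

We choose $H_j$, $r_j$ and $w_j^0,\dots,w_j^{r_j}$ inductively by Theorem \ref{thm.gap}, with $\eps=2^{-j}$ and $K=2^jk_{j-1}^2$. Here $k_0=1$, and $k_j$ is the largest dimension of an algebra $M_j$ that can be built from the first $j$ choices.

Put $X=\prod_j\Z/2r_j\Z$, and let $|x_j|\in\{0,\dots,r_j\}$ be the distance from $x_j$ to $0$. For $x\in X$, denote by $S(x)$ the infinite product of the preconnections $w_j^{|x_j|}$. By Lemma \ref{lem.prod}, this is a hyperfinite $A_\infty$-subfactor of index $\delta^2$. Put
$$\ell_j(x)=\prod_{i\le j}(r_i+|x_i|)\;,$$
and note that $\dim N_j/\ell_j(x)^2$ does not depend on $x$. Our family consists of the amplifications $S(x)^s$, $s>0$. It is Borel, because each finite stage only depends on finitely many coordinates of $x$.

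We first transfer the spectral gap to $S(x)=(N\subset M)$. A finite family of contractions $m_1,\dots,m_n\in M$ is called an \emph{$\eps$-frame} if the matrix $(E_N(m_i^*m_k))$ has norm at most $(1+\eps)n\delta^{-2}$. This norm equals $\|\sum m_ie_Nm_i^*\|$. Popa's relative Dixmier theorem \cite{Po99} says that for a finite index inclusion of II$_1$ factors $M\subset M_1$, the norm closed convex hull of the $\mathcal U(M)$-conjugates of any element of $M_1$ meets $M'\cap M_1$. Applying it to $e_N$, we find $\eps$-frames of unitaries for every $\eps>0$.

\begin{lemma}\label{lem.limit}
Fix an $\eps$-frame. Let $\cK,\cK'$ be Hilbert spaces of dimension at most $k_j$, and let $S_{ik}:\cK\to\cK'$ be operators such that the matrix $(S_{ik})$ and its transpose are contractions. For $y\in\cK\ot N$ and $z\in\cK'\ot M$, put $y_j=E_{N_j}(y)$ and $z_j=E_{M_j}(z)$. Then
\begin{multline*}
\Bigl|\frac1n\sum_{i,k}\langle(S_{ik}\ot1)\,m_i\,y\,m_k^*,z\rangle\Bigr|\\
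\le\sqrt{1+\eps}\,\bigl(\|y_j\|_2\|z_j\|_2+(1-\sigma)\|y-y_j\|_2\|z-z_j\|_2\bigr)+o(1)\|y\|_\infty\|z\|_\infty\;,
\end{multline*}
where $o(1)$ tends to zero as $j\to\infty$, uniformly in $\cK,\cK',S,y,z$.
\end{lemma}
\begin{proof}
For $l\ge j$, let $\Phi_l(y,z)$ be the sum on the left with every $m_i$ replaced by $m_{i,l}=E_{M_l}(m_i)$. By the Kadison--Schwarz inequality, the $m_{i,l}$ form an $\eps$-frame for $N_l\subset M_l$.

Write $N_l=\bigoplus_{a\text{ odd}}B(K_a)$ and $M_l=\bigoplus_{c\text{ even}}B(K_c)$, where $K_c=\bigoplus_{e_-=c}K_{e_+}$, with inclusions $V_e:K_{e_+}\to K_{e_-}$. Then $E_{N_l}(m)=\sum_e(\delta\theta_e)^{-1}V_e^*mV_e$. Let $w$ be the $(l+1)$-st preconnection and $A$ its algebra. Both $N_{l+1}$ and $M_{l+1}$ have the form $\bigoplus\Hom(K_{a'},K_a)\ot p_aAp_{a'}$, the sum being over odd, respectively even, vertices. The inclusion is
$$\xi\ot y\mapsto\sum_{e,f}V_e\,\xi\,V_f^*\ot\al_w(y)_{ef}\;,$$
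and $E_B$ corresponds to $E_{N_l}$, respectively $E_{M_l}$. The trace $\tau$ is a multiple of the tensor product of the usual trace and $\tr$, and the multiple is $\delta$ times smaller on $M_{l+1}$ than on $N_{l+1}$.

It follows that on $N_{l+1}$ and $M_{l+1}$, the form $\Phi_l$ equals $\sqrt{1+\eps}\,\langle\Psi_w\,\cdot\,,\cdot\,\rangle$, where for $e_-,f_-$ even,
$$\Sigma_{ef}=\frac{\delta^{1/2}}{n\sqrt{1+\eps}}\sum_{i,k}S_{ik}\ot\bigl(\xi\mapsto m_{i,l}V_e\,\xi\,V_f^*m_{k,l}^*\bigr)\;,$$
and $\Sigma_{ef}=0$ otherwise.

We check \eqref{eq.coef}. The first matrix is the product of three contractions:
\begin{itemize}
\item the matrix of left multiplications by $(\delta/(n(1+\eps)\theta_e))^{1/2}\,m_{i,l}V_e$, with rows $e$ and columns $i$, which is a contraction by the frame condition;
\item the matrix $(S_{ik})$;
\item the matrix of right multiplications by $n^{-1/2}V_f^*m_{k,l}^*$, with rows $k$ and columns $f$, which is a contraction because the $m_{k,l}$ are.
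\end{itemize}
The second matrix is handled symmetrically, with the transpose of $S$. The dimension of this coefficient system is at most $Ck_l^2$, and the identification increases $\|\cdot\|_\infty$ by at most a factor $C$. So for large $j$, Theorem \ref{thm.gap} gives
\begin{multline*}
|\Phi_l(y_{l+1},z_{l+1})-\Phi_l(y_l,z_l)|\\
\le\sqrt{1+\eps}\,\bigl((1-\sigma)\|y_{l+1}-y_l\|_2\|z_{l+1}-z_l\|_2+C2^{-l}\|y\|_\infty\|z\|_\infty\bigr)\;.
\end{multline*}
Since $\|\Psi_w\|\le1$, we also have $|\Phi_j(y_j,z_j)|\le\sqrt{1+\eps}\,\|y_j\|_2\|z_j\|_2$.

It remains to compare $\Phi_{l+1}$ and $\Phi_l$ at $(y_{l+1},z_{l+1})$. Every term of the difference contains an increment $m_{i,l+1}-m_{i,l}$, which is orthogonal to $M_l$. So we can rewrite the difference in such a way that every term contains a second increment, of $y$, of $z$ or of some $m_k$. Bound the two increments in $\|\cdot\|_2$ and the rest in $\|\cdot\|_\infty$. By the Cauchy--Schwarz inequality, the sum over $l\ge j$ is at most a constant depending on $n$ times $\max_i\|m_i-m_{i,j}\|_2\,\|y\|_\infty\|z\|_\infty$. Summing all estimates over $l\ge j$ proves the lemma.
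\end{proof}

\begin{lemma}\label{lem.rigid}
If $S(x)\cong S(\tilde x)^s$, then $\ell_j(x)/\ell_j(\tilde x)\to s$.
\end{lemma}
\begin{proof}
Write $S(x)=(N\subset M)$ and $S(\tilde x)=(\widetilde N\subset\widetilde M)$. Choose a nonzero projection $p\in N_{j_0}$ with $s\tau(p)\le1$. We can identify $pNp\subset pMp$ with $\tilde p\widetilde N\tilde p\subset\tilde p\widetilde M\tilde p$, where $\tau(\tilde p)=s\tau(p)$. Let $\cQ_j\subset\cP_j$ be the image of $pN_jp\subset pM_jp$. Since the inclusion graph is $\Gamma$, we have $\dim\cP_j\le\delta^2\dim\cQ_j$.

Take orthonormal bases $(\xi_a)$ of $\cQ_j$ and $(\eta_c)$ of $\cP_j$, and put
$$y=\sum\bar\xi_a\ot\xi_a\in\overline{\cQ_j}\ot\widetilde N\;,\qquad z=\sum\bar\eta_c\ot\eta_c\in\overline{\cP_j}\ot\widetilde M\;.$$
The traces of the minimal projections of $N_j$ are proportional to $\mu$, and the same holds for $M_j$. So $\|y\|_\infty^2$ and $\|z\|_\infty^2$ are bounded by $\dim\cQ_j$ times a constant that does not depend on $j$.

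Choose an $\eps$-frame of unitaries $m_i$ in $\tilde p\widetilde M\tilde p$. Define $T_{ik}:\cQ_j\to\cP_j$ by $T_{ik}(\xi)=E_{\cP_j}(m_i\xi m_k^*)$. By the frame condition, $(T_{ik})$ and its transpose have norm at most $n\sqrt{1+\eps}/\delta$. Apply Lemma \ref{lem.limit} in $S(\tilde x)$ with $S_{ik}=\delta\,(n\sqrt{1+\eps})^{-1}\,\overline{T_{ik}}$. Since $E_{\cP_j}(m_i)\to m_i$, its left side equals
$$\frac\delta{n^2\sqrt{1+\eps}}\sum_{i,k,a}\|E_{\cP_j}(m_i\xi_am_k^*)\|_2^2=\frac{\delta-o(1)}{\sqrt{1+\eps}}\,\dim\cQ_j\;.$$
Its right side is at most $\sqrt{1+\eps}\,\|z\|_2\,(\|y\|_2^2-\sigma\|y-y_j\|_2^2)^{1/2}+o(\dim\cQ_j)$. We have $\|y\|_2^2=\dim\cQ_j$ and $\|z\|_2^2\le\delta^2\dim\cQ_j$. As $\eps$ is arbitrary, we conclude that $\|y_j\|_2^2/\dim\cQ_j\to1$.

On the other hand, $\|y_j\|_2^2\le\sum_\xi\|\tilde p\,\xi\,\tilde p\|_2^2$, where $\xi$ runs through an orthonormal basis of $\widetilde N_j$. Since $\widetilde N$ is a factor, the normalized trace of $E_{\widetilde N_j}(\tilde p)$ in each summand of $\widetilde N_j$ tends to $\tau(\tilde p)$. So this sum is $(\tau(\tilde p)^2+o(1))\dim\widetilde N_j$. In the same way, $\dim\cQ_j=(\tau(p)^2+o(1))\dim N_j$.

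Altogether, $\limsup_j\ell_j(x)/\ell_j(\tilde x)\le s$. The lemma follows by symmetry.
\end{proof}

\begin{lemma}\label{lem.close}
If $\sum_j2^{-j}|x_j-\tilde x_j|<\infty$, then $s=\lim_j\ell_j(x)/\ell_j(\tilde x)$ exists in $(0,\infty)$ and $S(x)\cong S(\tilde x)^s$.
\end{lemma}
\begin{proof}
The limit exists because $r_j\ge2^j$. By comparing with the coordinatewise maximum, we may assume that $|x_j|\le|\tilde x_j|$ for all $j$. Then $A_j=e_j\widetilde A_je_j$, where the projections $e_j$ decrease to a projection $e$ of normalized trace $s$ in both parities. Hence $\cA=e\widetilde\cA e$.

The partial isometries $Y_j=\widetilde W_jW_j^*$ satisfy $Y_j\al(a)=\widetilde\al(a)Y_j$ for all $a\in A_j$. By Theorem \ref{thm.gap}.3, they form a Cauchy sequence for $\|\cdot\|_2$. The limit has initial projection $e$ and final projection $\widetilde\al(e)$. It conjugates $N\subset M$ onto the reduction of $\widetilde N\subset\widetilde M$ by $\widetilde\al(e)$.
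\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.B}]
{\it Statement 1.} Let $y=(y^l)\in M'\cap N^\omega$ have trace zero. Since $M$ is a factor, $E_{M_j}(y^l)\to0$ along $\omega$ for every $j$. Apply Lemma \ref{lem.limit} with an $\eps$-frame of unitaries, $\cK=\cK'=\C$, $S$ the identity matrix, and both vectors equal to $y^l$. Let $l\to\omega$ and then $j\to\infty$. We get $\|y\|_2^2\le\sqrt{1+\eps}\,(1-\sigma)\|y\|_2^2$, so that $y=0$ when $\eps$ is small. This property passes to amplifications.

{\it Statement 2} is Lemma \ref{lem.rigid} with $\tilde x=x$.

{\it Statement 3.} The Polish group $G=\{g\in X\mid\sum_j2^{-j}|g_j|<\infty\}$ acts continuously on $X\times\R_+$ by
$$g\cdot(x,s)=\bigl(x+g,\;s\lim_j\ell_j(x)/\ell_j(x+g)\bigr)\;.$$
By Lemma \ref{lem.close}, the isomorphism class of $S(x)^s$ is constant on orbits. By Lemma \ref{lem.rigid}, an isomorphism between $S(x)^s$ and $S(\tilde x)^{\tilde s}$ forces $(r_j+|\tilde x_j|)/(r_j+|x_j|)\to1$. For fixed $x$, this holds only on a meager set of $\tilde x$. So every isomorphism class is meager in $X\times\R_+$, and so is every orbit.

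For generic $x$, both $|x_j|=0$ and $|x_j|=r_j$ occur infinitely often. Fix such an $x$ and any $s$. A neighborhood of the identity in $G$ contains all changes by $\pm1$ of one coordinate $j>j_1$, for some $j_1$. Each such step multiplies $s$ by a factor $1+O(2^{-j})$.

By these steps, we can give arbitrary values to finitely many coordinates $j>j_1$. After each step, we use much later coordinates to bring $s$ back as close as we wish to its initial value, and at the end we use them to move $s$ through any small interval. There is unlimited room for this in both directions, by our choice of $x$. So all local orbits of $(x,s)$ are somewhere dense. The same argument shows that its orbit is dense.

The action is thus generically turbulent. By Hjorth's theorem \cite[Theorem 3.18]{Hj00}, every Baire measurable assignment of countable structures that is constant up to isomorphism on orbits is constant up to isomorphism on a comeager set. Since the isomorphism classes of the $S(x)^s$ are meager, no such assignment is a complete invariant for them.
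\end{proof}

\end{document}
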